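\documentclass[a4paper,leqno,11pt]{amsart}

\usepackage{enumerate}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,breaklinks]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem*{theorem-A*}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\gap}{gap}
\newcommand*{\defeq}{\stackrel{\text{def}}{=}}

\begin{document}

\title[Uniform spectral gap for expander covers]{A short proof of the uniform spectral gap for expander covers of convex cocompact hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{resonances, Schottky groups, expanders, transfer operators, Patterson--Sullivan measure}

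\begin{abstract}
We give a short proof of Soares' theorem that finite covers of a Schottky surface have no new resonances in a fixed strip if their Schreier graphs are two-sided expanders. The proof rests on a variance identity for eigenfunctions of the transfer operator. It treats all frequencies at once with a bounded number of iterations, and it needs no Dolgopyat estimate, Fourier decay or Ruelle--Perron--Frobenius theorem as input.

The same argument shows that one-sided $\epsilon$-expansion suffices. It also widens the strip from $\exp(-c/\epsilon)$ to $c\epsilon$, which is the optimal order.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Spectral gap and expanders}
Brooks \cite{Brooks} and Burger \cite{Burger} showed that the first non-zero Laplace eigenvalue of a finite cover of a compact manifold is governed by the expansion of a graph attached to the cover. Bourgain--Gamburd--Sarnak \cite{BGS} carried this principle over to infinite-area hyperbolic surfaces of critical exponent $\delta>\frac12$. If $\delta\leqslant\frac12$ there are no eigenvalues, and resonances take their place.

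Let $\Gamma$ be a Schottky group with Schottky generators $S=\{\gamma_1,\dots,\gamma_m\}$, where $m\geqslant2$, and let $X=\Gamma\backslash\HH$. All non-elementary convex cocompact hyperbolic surfaces of infinite area have this form \cite[Theorem 15.3]{Borthwick}. The \textit{resonances} of $X$ are the poles of the meromorphically continued resolvent $(\Delta_X-s(1-s))^{-1}$. The rightmost one is simple and lies at the Hausdorff dimension $\delta\in(0,1)$ of the limit set $\Lambda$.

A finite-index subgroup $\Gamma'\subset\Gamma$ determines a cover $X'=\Gamma'\backslash\HH$. A resonance of $X'$ is \textit{new} if its multiplicity for $X'$ exceeds its multiplicity for $X$, and one sets
$$
\gap(X',X)\defeq\inf\{\delta-\mathrm{Re}(s): s\text{ is a new resonance of }X'\}.
$$
The subgroup also determines a connected $2m$-regular graph, the \textit{Schreier graph} of the action of $S\cup S^{-1}$ on $\Gamma/\Gamma'$. This graph is an \textit{$\epsilon$-expander} if its non-trivial adjacency eigenvalues are at most $2m(1-\epsilon)$. It is a \textit{two-sided} $\epsilon$-expander if their absolute values obey that bound. The main theorem of Soares \cite{Soares} is the following.

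\begin{theorem-A*}
There is $c=c(\Gamma)>0$ such that every family $(X_n)$ of finite covers of $X$ whose Schreier graphs are two-sided $\epsilon$-expanders satisfies $\inf_n\gap(X_n,X)\geqslant\exp(-c/\epsilon)$.
\end{theorem-A*}

To our knowledge, the proof in \cite{Soares} is the only one available. For large $|\mathrm{Im}(s)|$ it uses the uniform Dolgopyat estimate of Magee--Naud \cite{MN}. That estimate depends on the Fourier decay theorem of Bourgain--Dyatlov \cite{BD}, and hence on sum-product estimates. The earlier high-frequency bounds, for a single surface \cite{Naud} and for congruence covers \cite{OW,MOW}, use instead the cones and auxiliary operators of Dolgopyat \cite{Dol}. Bounded frequencies are reduced to large ones in \cite{Soares} by taking tensor powers. Near $s=\delta$, expansion is brought in through Ihara's recursion and a decoupling argument.

\subsection{Statement of results}
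We replace these steps by one elementary argument, which proves a stronger statement.

\begin{theorem}[Main Theorem]\label{thm:main}
There is $c=c(\Gamma)>0$ such that every family $(X_n)$ of finite covers of $X$ whose Schreier graphs are $\epsilon$-expanders satisfies
$$
\inf_n\gap(X_n,X)\geqslant c\epsilon .
$$
\end{theorem}

This contains Theorem A, because $c\epsilon\geqslant\exp(-c^{-1}/\epsilon)$. The first part of the proof makes no use of expansion, and gives:

\begin{theorem}[Universal resonance-free region]\label{thm:universal}
There is $c=c(\Gamma)>0$ such that every resonance $\sigma+it$ of every finite cover of $X$ satisfies
$$
\sigma\leqslant\delta-c\min\{t^2,1\}.
$$
\end{theorem}

\begin{remark}
Theorem \ref{thm:universal} removes a factor $\log(1/|t|)$ from the corresponding bound in \cite{Soares} for small $t$. It includes the high-frequency strip of \cite{MN} and, since resonances are discrete, Naud's spectral gap for $X$ itself \cite{Naud}. Neither result is used below.
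\end{remark}

\begin{remark}
Cyclic covers show that the dependence on $\epsilon$ in Theorem \ref{thm:main} cannot be improved; see Remark \ref{rem:sharp}.
\end{remark}

\subsection{Outline of the proofs}
We quote the standard identities that turn a resonance into an eigenfunction of a transfer operator (Proposition \ref{prop:zeta}), and Sullivan's estimate $\mu(B(x,r))\asymp r^\delta$ for the Hausdorff measure on $\Lambda$ (Proposition \ref{prop:Sullivan}). The rest is proved here.

A new resonance $s=\delta-\eta+it$ gives a vector-valued function $f$ on $\Lambda$ such that $f(x)$ is a weighted mean of vectors $v_\ba(x)$, one for each inverse branch $\gamma_\ba$ of length $N$. Normalize $f$ in $L^2$ of the invariant measure, and suppose that $\eta$ is small. The proof has four steps, and in each of them $N$ depends only on $\Gamma$.
\begin{enumerate}[(1)]
\item By invariance of the measure, the variance of the $v_\ba(x)$ has integral $O(\eta)$. So, on average, each single branch nearly reproduces $f$.
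\item The branches contract, so the pointwise Lipschitz constant of $f$ has $L^2$-norm $O(\sqrt\eta+|s-\delta|)$.
\item Each branch now predicts $f(y)$ as an explicit scalar multiple of $f(x)$. Two branches with different last letters make different predictions. Comparing them forces $|s-\delta|\ll\sqrt\eta$.
\item By (2) and (3), $f$ is within $O(\sqrt\eta)$ of a locally constant function. Its values are almost invariant vectors, whence $\epsilon\ll\eta$.
\end{enumerate}
The saving comes from step (2). Since the Lipschitz constant is measured in the same norm as the variance, all errors can be absorbed after integration, and $\|f\|_\infty$ never has to be compared with $\|f\|_2$ at high frequency.

Several of the ideas are borrowed. The reduction to eigenfunctions and most of our notation follow \cite{Soares}, and step (1) is an integrated form of the convexity argument applied there at a maximum of $|f|$. Convexity of Hilbert space was used to relate real twisted transfer operators to almost invariant vectors by Dougall \cite{Dougall} and Coulon--Dal'Bo--Sambusetti \cite{CDS}, following Stadlbauer \cite{Stadlbauer}. Step (2) is an inequality of Lasota--Yorke type for a pointwise gradient in the spirit of Haj\l{}asz \cite{Haj}. Working in $L^2$ and comparing two branches at scale $1/|t|$ are ideas of Dolgopyat \cite{Dol}, adapted to limit sets by Naud \cite{Naud} and to regular sets by Dyatlov--Jin \cite{DJ}. Phases are computed from the poles of the branches as in \cite{BD,MN}.

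\subsection{Structure of the paper}
Background material is collected in \S\ref{sec:prelim}. Steps (1)--(3) are carried out in \S\ref{sec:universal} and step (4) in \S\ref{sec:main}.

\subsection{Notation}
Both $A\ll B$ and $A=O(B)$ mean $|A|\leqslant CB$, where $C$ depends only on $\Gamma$ with its Schottky data. In particular, \textit{implied constants never depend on the word length $N$, on $s$, or on the representation}. We write $A\asymp B$ if $A\ll B\ll A$. We put $s=\sigma+it$ and $[2m]=\{1,\dots,2m\}$. The norm of a representation space is denoted by $|\cdot|$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Schottky groups}
The Schottky data consist of open disks $D_1,\dots,D_{2m}\subset\C$, centered on $\R$ and with pairwise disjoint closures, and of elements $\gamma_1,\dots,\gamma_{2m}\in\mathrm{SL}_2(\R)$ generating $\Gamma$. With indices read modulo $2m$, they satisfy
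$$
\gamma_{i+m}=\gamma_i^{-1},\qquad \gamma_i(\overline{\C}\smallsetminus D_i)=\overline{D_{i+m}};
$$
see \cite[Chapter 15]{Borthwick}. The limit set $\Lambda\subset\R$ is $\Gamma$-invariant and is the union of the infinite compact sets $\Lambda_j\defeq\Lambda\cap D_j$. Consequently,
\begin{equation}\label{eq:markov}
\gamma_i(\Lambda\smallsetminus\Lambda_i)=\Lambda_{i+m},\qquad \gamma_i(\Lambda_i)=\Lambda\smallsetminus\Lambda_{i+m}.
\end{equation}
For $\gamma\in\Gamma$ and $x,y\in\Lambda$ we have $\gamma'(x)>0$ and
\begin{equation}\label{eq:mobius}
|\gamma x-\gamma y|^2=\gamma'(x)\gamma'(y)|x-y|^2 .
\end{equation}

\subsection{Twisted Selberg zeta functions and transfer operators}
Let $(\rho,V)$ be a finite-dimensional unitary representation of $\Gamma$. Its zeta function is
$$
Z_\Gamma(s,\rho)\defeq\prod_{[\gamma]}\prod_{k\geqslant0}\det\big(1-\rho(\gamma)e^{-(s+k)\ell(\gamma)}\big),
$$
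where $[\gamma]$ runs over the primitive hyperbolic conjugacy classes and $\ell(\gamma)$ is the displacement length. For $\sigma>\delta$ the product converges absolutely and does not vanish. When $\rho$ is trivial we write $Z_\Gamma(s)$. The transfer operator acts on square-integrable holomorphic functions $F\colon\bigcup_jD_j\to V$ by
$$
\mathcal{L}_{s,\rho}F(z)\defeq\sum_{i\neq j}\gamma_i'(z)^s\rho(\gamma_i)^{-1}F(\gamma_iz),\qquad z\in D_j .
$$
Here the power is defined by the branch of $\log\gamma_i'$ that is real on $D_j\cap\R$.

\begin{prop}[Standard identities]\label{prop:zeta}
Let $\Gamma'\subset\Gamma$ have finite index, and let $\lambda^0$ be the permutation representation of $\Gamma$ on the functions of sum zero on $\Gamma/\Gamma'$.
\begin{enumerate}[(1)]
\item \textup{(\cite{JNS})} The operators $\mathcal{L}_{s,\rho}$ are of trace class, and $\det(1-\mathcal{L}_{s,\rho})$ is an entire continuation of $Z_\Gamma(s,\rho)$.
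\item \textup{(\cite{PP}, \cite[Chapter 10]{Borthwick})} In the half-plane $\sigma>0$, the resonances of $\Gamma'\backslash\HH$ coincide with the zeros of $Z_{\Gamma'}$, multiplicities included.
\item \textup{(\cite{VZ,FP})} $Z_{\Gamma'}(s)=Z_\Gamma(s)Z_\Gamma(s,\lambda^0)$.
\end{enumerate}
\end{prop}

Thus the new resonances with $\sigma>0$ are the zeros of $Z_\Gamma(s,\lambda^0)$ in that half-plane.

\subsection{Schreier graphs}
The operator $T(\rho)\defeq\frac1{2m}\sum_{i=1}^{2m}\rho(\gamma_i)$ is self-adjoint, of norm at most $1$. Expanding the squares gives
\begin{equation}\label{eq:energy}
\langle(1-T(\rho))u,u\rangle=\frac1{4m}\sum_{i=1}^{2m}|\rho(\gamma_i)u-u|^2,\qquad u\in V .
\end{equation}
The adjacency operator of the Schreier graph acts on functions of sum zero as $2m\,T(\lambda^0)$. So the graph is an $\epsilon$-expander exactly when all eigenvalues of $T(\lambda^0)$ are at most $1-\epsilon$.

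\subsection{Reduced words and bounds for derivatives}
For $N\geqslant1$ and $j\in[2m]$, let $W_N^j$ be the set of words $\ba=a_1\cdots a_N$ in the alphabet $[2m]$ with $a_k\neq a_{k+1}+m$ for $k<N$ and $a_N\neq j$. Put $\gamma_\ba=\gamma_{a_1}\cdots\gamma_{a_N}$. Iterating \eqref{eq:markov} shows that $\gamma_\ba(\Lambda_j)\subset\Lambda_{a_1+m}$ for $\ba\in W_N^j$, and that
\begin{equation}\label{eq:partition}
\Lambda=\bigsqcup_{j\in[2m]}\ \bigsqcup_{\ba\in W_N^j}\gamma_\ba(\Lambda_j).
\end{equation}
For $x,y\in\Lambda_j$ and $\ba\in W_N^j$ define
$$
\tau_\ba=\tau_\ba(x,y)\defeq\log\gamma_\ba'(y)-\log\gamma_\ba'(x).
$$

\begin{lemma}[Distortion]\label{lem:distortion}
There is $\theta=\theta(\Gamma)\in(0,1)$ such that for all $x,y\in\Lambda_j$ and $\ba,\bb\in W_N^j$:
\begin{enumerate}[(1)]
\item $|\log\gamma_\ba'(x)|\ll N$ and $|\gamma_\ba x-\gamma_\ba y|\ll\theta^N|x-y|$;
\item $|\tau_\ba|\ll|x-y|$;
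\item if $a_N\neq b_N$, then $|\tau_\ba-\tau_\bb|\asymp|x-y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound is the chain rule. For $i\neq j$, the disk $\gamma_i(D_j)$ is relatively compact in $D_{i+m}$. By the Schwarz--Pick lemma, the maps $\gamma_i\colon D_j\to D_{i+m}$ therefore contract the Poincar\'e metrics of the disks by a common factor $\theta<1$. On the compact set $\Lambda$ these metrics have densities $\asymp1$. Hence $\gamma_\ba'\ll\theta^N$ on $\Lambda_j$, and \eqref{eq:mobius} completes (1).

The pole $\xi_\ba=\gamma_{a_N}^{-1}\cdots\gamma_{a_1}^{-1}(\infty)$ of $\gamma_\ba$ lies in $D_{a_N}\cap\R$, and $\gamma_\ba'(u)$ is a constant multiple of $(u-\xi_\ba)^{-2}$. Therefore
$$
\tau_\ba=-\int_x^y\frac{2\,du}{u-\xi_\ba},\qquad
\tau_\bb-\tau_\ba=\int_x^y\frac{2(\xi_\ba-\xi_\bb)\,du}{(u-\xi_\ba)(u-\xi_\bb)} .
$$
Points in different disks are at distance $\asymp1$, which gives (2). If $a_N\neq b_N$, then $u$, $\xi_\ba$, $\xi_\bb$ lie in three different disks. The last integrand then has constant sign and absolute value $\asymp1$, which gives (3).
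\end{proof}

\subsection{The Patterson--Sullivan measure}
Let $\mu$ be the $\delta$-dimensional Hausdorff measure on $\Lambda$. It obeys the change of variables rule $d\mu(\gamma x)=\gamma'(x)^\delta d\mu(x)$ for $\gamma\in\Gamma$. The following estimate is due to Sullivan \cite{Sullivan}; see also \cite[Lemma 14.13 and Theorem 14.14]{Borthwick}.

\begin{prop}[Regularity]\label{prop:Sullivan}
For $x\in\Lambda$ and $0<r\leqslant1$ we have $\mu([x-r,x+r])\asymp r^\delta$.
\end{prop}

We use the classical formula for the invariant density,
$$
\varphi(x)\defeq\int_{\Lambda\smallsetminus\Lambda_j}|x-\xi|^{-2\delta}\,d\mu(\xi),\qquad x\in\Lambda_j .
$$
This function is Lipschitz and satisfies $\varphi\asymp1$. Let $\nu$ be the probability measure proportional to $\varphi\mu$, and let $\|\cdot\|_2$ be the norm of $L^2(\nu)$. Proposition \ref{prop:Sullivan} holds for $\nu$ as well. For $x\in\Lambda_j$ and $\ba\in W_N^j$ set
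$$
w_\ba(x)\defeq\gamma_\ba'(x)^\delta\,\frac{\varphi(\gamma_\ba x)}{\varphi(x)},\qquad
P_Ng(x)\defeq\sum_{\ba\in W_N^j}w_\ba(x)\,g(\gamma_\ba x).
$$

\begin{lemma}[Weights]\label{lem:weights}
Let $x,y\in\Lambda_j$, and let $g$ be a bounded Borel function on $\Lambda$.
\begin{enumerate}[(1)]
\item The weights $w_\ba(x)$, $\ba\in W_N^j$, sum to $1$. The words ending in a given letter $i\neq j$ have total weight $w_i(x)\gg1$.
\item $|w_\ba(y)-w_\ba(x)|\ll|x-y|\,w_\ba(x)$ and $w_\ba(y)\asymp w_\ba(x)$.
\item $\int P_Ng\,d\nu=\int g\,d\nu$ and $\|P_Ng\|_2\leqslant\|g\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\neq j$, the identities \eqref{eq:markov} and \eqref{eq:mobius} give
$$
\gamma_i'(x)^\delta\varphi(\gamma_ix)
=\int_{\Lambda_i}\frac{\gamma_i'(x)^\delta\gamma_i'(\xi)^\delta}{|\gamma_ix-\gamma_i\xi|^{2\delta}}\,d\mu(\xi)
=\int_{\Lambda_i}\frac{d\mu(\xi)}{|x-\xi|^{2\delta}} .
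$$
Summing over $i\neq j$ proves (1) for $N=1$. The general case follows by induction from $w_{\ba i}(x)=w_\ba(\gamma_ix)w_i(x)$. Since $\log\varphi$ is Lipschitz, Lemma \ref{lem:distortion} gives $|\log w_\ba(y)-\log w_\ba(x)|\ll|x-y|$, which implies (2). Finally, a change of variables gives
$$
\int_{\Lambda_j}w_\ba(x)g(\gamma_\ba x)\,d\nu(x)=\int_{\gamma_\ba(\Lambda_j)}g\,d\nu .
$$
Summing over the partition \eqref{eq:partition} yields the equality in (3). The inequality follows from it and from $|P_Ng|^2\leqslant P_N(|g|^2)$.
\end{proof}

\section{Proof of Theorem \ref{thm:universal}}\label{sec:universal}

We prove the following statement about arbitrary twists.

\begin{theorem}[Zeros near the line $\sigma=\delta$]\label{thm:parabola}
There is $\eta_0=\eta_0(\Gamma)>0$ with the following property. If $\rho$ is a finite-dimensional unitary representation of $\Gamma$ and $s$ is a zero of $Z_\Gamma(\cdot,\rho)$ with $\sigma\geqslant\delta-\eta_0$, then $|s-\delta|\ll\sqrt{\delta-\sigma}$.
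\end{theorem}

Theorem \ref{thm:universal} follows. Indeed, we may take $\eta_0<\delta$. By Proposition \ref{prop:zeta}, a resonance of a finite cover then satisfies either $\delta-\sigma>\eta_0$ or $\delta-\sigma\gg t^2$.

For the rest of this section, fix $(\rho,V)$ and a zero $s$, and write
$$
\eta\defeq\delta-\sigma\geqslant0,\qquad\alpha\defeq s-\delta=-\eta+it .
$$
We assume $\eta\leqslant\eta_0$. The constant $\eta_0\leqslant1$ will be decreased finitely many times, in a way that depends only on $\Gamma$.

\subsection{The normalized eigenfunction}
By Proposition \ref{prop:zeta}(1), there is a holomorphic $F\neq0$ with $\mathcal{L}_{s,\rho}F=F$. Each $\Lambda_j$ accumulates in $D_j$, so $F$ does not vanish identically on $\Lambda$, which is the support of $\nu$. We may thus scale the Lipschitz function $f\defeq F/\varphi\colon\Lambda\to V$ so that $\|f\|_2=1$. At $x\in\Lambda_j$, the equation $\mathcal{L}_{s,\rho}^NF=F$ reads
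\begin{equation}\label{eq:mean}
f(x)=\sum_{\ba}w_\ba(x)v_\ba(x),\qquad
v_\ba(x)\defeq\gamma_\ba'(x)^\alpha\rho(\gamma_\ba)^{-1}f(\gamma_\ba x).
\end{equation}
Here and below, $\ba$ runs over $W_N^j$. We introduce the standard deviation of this mean and the pointwise Lipschitz constant of $f$:
$$
E_N(x)\defeq\Big(\sum_{\ba}w_\ba(x)|v_\ba(x)-f(x)|^2\Big)^{1/2},\qquad
G(x)\defeq\sup_{y\in\Lambda_j\smallsetminus\{x\}}\frac{|f(y)-f(x)|}{|y-x|}.
$$
The function $G$ is bounded and lower semicontinuous, so $\|G\|_2<\infty$.

We only use word lengths with $N\eta\leqslant1$. For these, Lemma \ref{lem:distortion} gives
\begin{equation}\label{eq:moduli}
|\gamma_\ba'(x)^\alpha|^2=1+O(N\eta),\qquad |e^{\alpha\tau_\ba}|\asymp1,\qquad |e^{\alpha\tau_\ba}-1|\ll|\alpha||x-y|
\end{equation}
for all $x,y\in\Lambda_j$, whatever the size of $t$. (The last bound uses $|e^z-1|\leqslant|z|e^{|\mathrm{Re}(z)|}$.) By the definition of $\tau_\ba$,
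$$
v_\ba(y)-e^{\alpha\tau_\ba}v_\ba(x)=\gamma_\ba'(y)^\alpha\rho(\gamma_\ba)^{-1}\big(f(\gamma_\ba y)-f(\gamma_\ba x)\big).
$$
Since $\rho$ is unitary and both $\gamma_\ba x$ and $\gamma_\ba y$ lie in $\Lambda_{a_1+m}$, it follows that
\begin{equation}\label{eq:transport}
|v_\ba(y)-e^{\alpha\tau_\ba}v_\ba(x)|\ll\theta^N|x-y|\,G(\gamma_\ba x).
\end{equation}

\subsection{Two a priori estimates}

\begin{lemma}[Variance estimate]\label{lem:variance}
If $N\eta\leqslant1$, then $\|E_N\|_2\ll\sqrt{N\eta}$.
\end{lemma}

\begin{proof}
Expand the square, and use \eqref{eq:mean} and \eqref{eq:moduli}:
$$
E_N^2=\sum_\ba w_\ba|v_\ba|^2-|f|^2\leqslant(1+O(N\eta))\,P_N(|f|^2)-|f|^2 .
$$
By Lemma \ref{lem:weights}(3), both $P_N(|f|^2)$ and $|f|^2$ have integral $1$.
\end{proof}

\begin{lemma}[Lipschitz estimate]\label{lem:lipschitz}
If $\eta_0$ is small enough, then $\|G\|_2\ll\sqrt\eta+|\alpha|$.
\end{lemma}

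\begin{proof}
Let $x,y\in\Lambda_j$ and $N\eta\leqslant1$. The weights sum to $1$ at both points, so \eqref{eq:mean} gives
\begin{align*}
f(y)-f(x)&=\sum_\ba\big(w_\ba(y)-w_\ba(x)\big)\big(v_\ba(x)-f(x)\big)\\
&\qquad+\sum_\ba w_\ba(y)\big(v_\ba(y)-v_\ba(x)\big).
\end{align*}
The first sum is $O(|x-y|E_N(x))$, by Lemma \ref{lem:weights}(2) and Cauchy--Schwarz. In the second sum $w_\ba(y)\ll w_\ba(x)$, while \eqref{eq:moduli} and \eqref{eq:transport} give
$$
|v_\ba(y)-v_\ba(x)|\ll|x-y|\big(|\alpha||f(\gamma_\ba x)|+\theta^NG(\gamma_\ba x)\big).
$$
Dividing by $|x-y|$ and taking the supremum over $y$, we obtain the pointwise bound
$$
G\ll E_N+|\alpha|\,P_N(|f|)+\theta^NP_NG .
$$
Lemmas \ref{lem:variance} and \ref{lem:weights}(3) now yield
$$
\|G\|_2\leqslant C\big(\sqrt{N\eta}+|\alpha|+\theta^N\|G\|_2\big),
$$
with $C=C(\Gamma)$ independent of $N$. Choose $N=N(\Gamma)$ with $C\theta^N\leqslant\frac12$, require $\eta_0\leqslant1/N$, and move the last term to the left.
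\end{proof}

\subsection{Finishing the proof of Theorem \ref{thm:parabola}}
Let $N$ again be any length with $N\eta\leqslant1$, and let $x,y\in\Lambda_j$. Write $f(y)-e^{\alpha\tau_\ba}f(x)$ as
$$
\big(f(y)-v_\ba(y)\big)+\big(v_\ba(y)-e^{\alpha\tau_\ba}v_\ba(x)\big)+e^{\alpha\tau_\ba}\big(v_\ba(x)-f(x)\big).
$$
Take norms and average with the weights $w_\ba(x)\asymp w_\ba(y)$. Using Cauchy--Schwarz for the outer terms and \eqref{eq:transport} for the middle one, we get
$$
\sum_\ba w_\ba(x)\,|f(y)-e^{\alpha\tau_\ba}f(x)|\ll R\defeq E_N(x)+E_N(y)+\theta^N|x-y|\,P_NG(x).
$$
By Lemma \ref{lem:weights}(1), each letter $i\neq j$ is therefore the last letter of some word $\ba$ with $|f(y)-e^{\alpha\tau_\ba}f(x)|\ll R$. As $m\geqslant2$, we can take two such words $\ba,\bb$ with $a_N\neq b_N$. Subtracting eliminates $f(y)$, and since $|e^{\alpha\tau_\bb}|\asymp1$ we obtain
\begin{equation}\label{eq:twobranches}
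|e^{\alpha(\tau_\ba-\tau_\bb)}-1|\,|f(x)|\ll R .
\end{equation}

Recall from Lemma \ref{lem:distortion}(3) that $|\tau_\ba-\tau_\bb|\asymp|x-y|$. Put
$$
r\defeq\frac{r_0}{1+|\alpha|}.
$$
We choose $r_0=r_0(\Gamma)\in(0,1]$ smaller than the distance between any two of the disks, and so small that $|x-y|\leqslant r$ implies $|\alpha(\tau_\ba-\tau_\bb)|\leqslant\frac12$. Since $|e^z-1|\geqslant|z|/2$ for $|z|\leqslant\frac12$, inequality \eqref{eq:twobranches} gives
\begin{equation}\label{eq:pointwise}
|\alpha||x-y||f(x)|\ll E_N(x)+E_N(y)+\theta^Nr\,P_NG(x)
\end{equation}
for all $x,y\in\Lambda$ with $|x-y|\leqslant r$. The words $\ba$ and $\bb$, which depended on $x$ and $y$, no longer appear.

We now integrate. Since $\delta>0$, Proposition \ref{prop:Sullivan} provides $\kappa=\kappa(\Gamma)\in(0,1)$ such that
$$
\nu\{y\in\Lambda:\kappa r<|x-y|\leqslant r\}\asymp r^\delta\qquad\text{for every }x\in\Lambda .
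$$
Restrict the measure $r^{-\delta}\,\nu\otimes\nu$ to the symmetric set $\{\kappa r<|x-y|\leqslant r\}$. Both marginals of the resulting measure are comparable to $\nu$. Taking $L^2$-norms in \eqref{eq:pointwise} with respect to it, and then applying Lemmas \ref{lem:variance} and \ref{lem:lipschitz}, we find
$$
r|\alpha|\ll\|E_N\|_2+\theta^Nr\|G\|_2\ll\sqrt{N\eta}+\theta^Nr|\alpha| .
$$
The implied constants do not depend on $N$. Choose $N=N(\Gamma)$ so large that the last term can be absorbed on the left, and require $\eta_0\leqslant1/N$. Then
$$
\frac{|\alpha|}{1+|\alpha|}\ll\sqrt\eta .
$$
If $\eta_0$ is small enough, the left side is at most $\frac12$. Hence $|\alpha|\leqslant1$, and so $|\alpha|\ll\sqrt\eta$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Here too we prove a statement about arbitrary twists.

\begin{theorem}[Zero-free strip]\label{thm:strip}
Let $(\rho,V)$ be a finite-dimensional unitary representation of $\Gamma$ such that all eigenvalues of $T(\rho)$ are at most $1-\epsilon$, where $\epsilon>0$. Then every zero $s$ of $Z_\Gamma(\cdot,\rho)$ satisfies $\delta-\sigma\gg\epsilon$.
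\end{theorem}

\begin{proof}
If there is a zero then $V\neq0$, so $\epsilon\leqslant2$. We may therefore assume $\eta=\delta-\sigma\leqslant\eta_0$ and use the notation of \S\ref{sec:universal}. Theorem \ref{thm:parabola} and Lemmas \ref{lem:variance} and \ref{lem:lipschitz} give
$$
|\alpha|+\|E_1\|_2+\|G\|_2\ll\sqrt\eta .
$$
Since $\nu(\Lambda_j)\gg1$, each $\Lambda_j$ contains a point $x_j$ with $E_1(x_j)+G(x_j)\ll\sqrt\eta$. Put $u_j=f(x_j)$. The bound on $G(x_j)$ gives
\begin{equation}\label{eq:constant}
f=u_j+O(\sqrt\eta)\quad\text{everywhere on }\Lambda_j .
\end{equation}
In particular $|u_j|\ll1$, because $\|f\|_2=1$.

Let $i\neq j$. As $w_i(x_j)\gg1$, the bound on $E_1(x_j)$ gives
$$
u_j=\gamma_i'(x_j)^\alpha\rho(\gamma_i)^{-1}f(\gamma_ix_j)+O(\sqrt\eta).
$$
Here $\gamma_i'(x_j)^\alpha=1+O(\sqrt\eta)$ and $\gamma_ix_j\in\Lambda_{i+m}$. So \eqref{eq:constant} yields
\begin{equation}\label{eq:relations}
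\rho(\gamma_i)u_j=u_{i+m}+O(\sqrt\eta)\qquad\text{whenever }i\neq j .
\end{equation}
The main term on the right does not involve $j$. Given $j$, choose $i\notin\{1,j\}$ and compare \eqref{eq:relations} for the pairs $(i,j)$ and $(i,1)$. This shows that $u_j=u_1+O(\sqrt\eta)$.

Thus $f=u_1+O(\sqrt\eta)$ on all of $\Lambda$, which forces $|u_1|\geqslant\frac12$ if $\eta_0$ is small enough. Moreover, \eqref{eq:relations} becomes $|\rho(\gamma_i)u_1-u_1|\ll\sqrt\eta$ for every $i\in[2m]$. By \eqref{eq:energy},
\[
\frac{\epsilon}{4}\leqslant\langle(1-T(\rho))u_1,u_1\rangle=\frac1{4m}\sum_{i=1}^{2m}|\rho(\gamma_i)u_1-u_1|^2\ll\eta . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $s$ be a new resonance of some $X_n$. Then this cover is non-trivial, so $\epsilon\leqslant2$. If $\sigma\leqslant0$, we have $\delta-\sigma\geqslant\delta\epsilon/2$. If $\sigma>0$, then $s$ is a zero of $Z_\Gamma(\cdot,\lambda^0)$ by Proposition \ref{prop:zeta}, and Theorem \ref{thm:strip} gives $\delta-\sigma\gg\epsilon$.
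\end{proof}

\begin{remark}\label{rem:sharp}
The order $\epsilon$ is attained by cyclic covers, whose resonances near $\delta$ were studied in \cite{JNS}. Let $\chi_\beta$ be the character sending each of $\gamma_1,\dots,\gamma_m$ to $e^{i\beta}$, and let $X_n$ be the cover given by the kernel of $\chi_{2\pi/n}$. Then $\lambda^0=\bigoplus_{k=1}^{n-1}\chi_{2\pi k/n}$, so the Schreier graph is an $\epsilon_n$-expander with $\epsilon_n=1-\cos(2\pi/n)\asymp n^{-2}$. The determinant $Z_\Gamma(s,\chi_\beta)$ is holomorphic in $(s,\beta)$. It is even in $\beta$ because $\ell(\gamma^{-1})=\ell(\gamma)$, and for $\beta=0$ it has a simple zero at $s=\delta$. The implicit function theorem gives a zero $s(\beta)=\delta+O(\beta^2)$. Hence $\gap(X_n,X)\ll\epsilon_n$ for large $n$.
\end{remark}

\end{document}
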